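\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cT}{\mathcal T}
\newcommand{\er}{\mathsf e}
\newcommand{\la}{\lessapprox}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title[De Giorgi's conjecture for the extended Fisher-Kolmogorov P.D.E.]{De Giorgi's conjecture for the extended Fisher-Kolmogorov P.D.E. up to dimension eight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for $\beta\geq\sqrt8$ and $n\leq 7$, the bounded stable solutions of $\Delta^2u-\beta\Delta u+u^3-u=0$ in $\R^n$ are one-dimensional. We deduce the fourth order De Giorgi conjecture of Bonheure and Hamel in its whole range $n\leq 8$. Nothing is assumed on the growth of the energy or on the limits at infinity. The main geometric input is the stable Bernstein theorem.
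\end{abstract}

\maketitle

\section{Introduction and Statements}

The subject of this paper is the scalar extended Fisher-Kolmogorov P.D.E.
\begin{equation}\label{efk}
\Delta^2u-\beta\Delta u+W'(u)=0,\quad u:\R^n\to\R,\quad \beta\geq\sqrt8,\quad W(u)=\tfrac14(u^2-1)^2,
\end{equation}
which goes back to Dee and van Saarloos \cite{dee}. Its bounded solutions are analytic, with bounded derivatives of every order. A solution is \emph{stable} if
\begin{equation}\label{stable}
\int_{\R^n}\big[(\Delta\phi)^2+\beta|\nabla\phi|^2+W''(u)\phi^2\big]\geq0,\quad\forall\phi\in C^\infty_0(\R^n).
\end{equation}
Since $\beta\geq\sqrt8$, the corresponding O.D.E. has, up to translations, exactly one heteroclinic orbit $U$ from $-1$ to $1$ (cf. \cite{vdb,pt}). It is increasing, and it is odd once we set $U(0)=0$. We call \emph{planar} the solutions $U(e\cdot x-a)$, with $|e|=1$ and $a\in\R$. For $0\leq\beta<\sqrt8$ there is no monotone heteroclinic.

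In the vector case, Smyrnelis \cite{smy} found minimal solutions that are not one-dimensional already in $\R^2$, with the De Giorgi conjecture as a motivation. In the scalar case one expects rigidity. Bonheure and Hamel \cite[Conjecture 1.2]{bh} conjectured that, for $n\leq 8$, the level sets of a bounded solution of \eqref{efk} with $\partial_nu>0$ are hyperplanes. They proved the following statement of Gibbons type, which is the closest result on \eqref{efk} that we know in the literature:
\begin{itemize}
\item[(G)] If $\|u\|_{L^\infty}<\sqrt5$, and $u\to\pm1$ uniformly as $x_n\to\pm\infty$, then $u$ is an increasing function of $x_n$ alone.
\end{itemize}

For the second order equation $\Delta u=u^3-u$, the conjecture was proved by Ghoussoub and Gui \cite{gg} for $n=2$, by Ambrosio and Cabr\'e \cite{ac} for $n=3$, and by Savin \cite{savin} for $n\leq 8$ when $u\to\pm1$ as $x_n\to\pm\infty$. To remove this last assumption, one classifies the stable solutions in $\R^{n-1}$. This was recently done in $\R^3$ \cite{cfffs,llw1}, under an energy bound in $\R^4$ \cite{fs} and up to $\R^7$ \cite{llw2}, and without energy bound in $\R^7$ in the preprint \cite{oai} (see also \cite{lz}). The proofs in high dimensions use Modica's inequality, the monotonicity formula, and the regularity theory built on them. We do not have such an inequality for \eqref{efk}, and our proof uses no monotonicity formula for the energy. It relies instead on the stable Bernstein theorem:
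\begin{itemize}
\item[(B)] A smooth, connected, complete, two-sided stable minimal hypersurface immersed in $\R^n$, $4\leq n\leq7$, is a hyperplane.
\end{itemize}
This is due to Chodosh and Li \cite{cl} for $n=4$, to Chodosh, Li, Minter and Stryker \cite{clms} for $n=5$, to Mazet \cite{mazet} for $n=6$, and to Hong, Li and Wang \cite[Theorem 1.1]{hlw} for $n=7$.

Let us describe the argument. Suppose that $u$ is stable, nonconstant and not planar. Its nodal set consists of smooth sheets, except near a discrete set $Z$ of points at which $u$ does not resemble a planar solution. We consider the sum of the squared curvature and of the attraction between sheets, and integrate it over the points within distance $D$ of $Z$ or of another sheet. Using (B) and the Toda system satisfied by the sheets, we show that this integral is at most $CD^{n-3}$ for each point of $Z$. In the other direction, a test function built from the radii of the empty balls tangent to the sheets forces a growth like $D^{22/5}$. The two rates are incompatible when $n\leq7$.

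Several ideas come from other works. A stability test built from the radius of tangent balls, and combined with the interaction of the sheets, is central in \cite{oai}. There it is joined to a fourth moment estimate of the curvature in order to bound the energy, and (B) is not used. The differential inequality for this radius is that of Brendle \cite{br1,br2} and Andrews and Li \cite{al}. The reduction to a Toda system follows Wang and Wei \cite{ww}, and its integral estimate follows Farina \cite{far}. Inequality \eqref{sz} is a nonlocal form of that of Sternberg and Zumbrun \cite{sz}. Lemma \ref{tilt} combines the tilt inequalities of \cite{ss,ton} with the iteration of Bellettini \cite{bel}. We now state our results.

\begin{theorem}\label{th1}
Let $\beta\geq\sqrt8$ and $n\leq7$. Every bounded stable solution of \eqref{efk} is planar, or is one of the constants $\pm1$.
\end{theorem}

\begin{theorem}\label{th2}
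Let $\beta\geq\sqrt8$ and $n\leq8$. Every bounded solution of \eqref{efk} such that $\partial_nu>0$ is planar.
\end{theorem}

Theorem \ref{th2} is the conjecture of \cite{bh}, including the endpoint $\beta=\sqrt8$. The recent preprint \cite{hlw} is needed only for the top dimension of each theorem. Since stability and monotonicity are preserved by adding variables, we assume from now on that $4\leq n\leq8$, and set $m:=n-1$. Constants may depend on $n$, $\beta$ and $u$.

\section{Properties of stable solutions and of their nodal set}\label{sec2}

Since $\beta\geq\sqrt8$, there are $0<\gamma\leq\gamma'$ such that
\[
P:=\Delta^2-\beta\Delta+2=(-\Delta+\gamma^2)(-\Delta+\gamma'^2).
\]
The kernel $K$ of $P^{-1}$ is the convolution of two Bessel kernels. It is radial and positive, $\int K=\frac12$, $|\nabla\log K|\leq C(1+|x|^{-1})$, and $\int Ke^{\gamma_0|x|}<\infty$ for $\gamma_0<\gamma$. A bounded solution of \eqref{efk} satisfies
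\begin{equation}\label{conv}
u=K*w,\quad\text{where } w:=g(u),\quad g(u):=3u-u^3.
\end{equation}

\begin{lemma}\label{bound}
A bounded solution of \eqref{efk} satisfies $|u|<1$, unless $u\equiv\pm1$.
\end{lemma}

\begin{proof}
We use an auxiliary function of Dunninger's type \cite{dun}. Let $v=\Delta u$, and let $\widetilde W=W1_{\{|u|>1\}}$, which is convex and $C^{1,1}$. Since $\Delta v=\beta v-W'(u)$, the function $h=\frac12v^2+\widetilde W(u)$ satisfies
\[
\Delta h\geq\beta v^2-|v|1_{\{|u|\leq1\}}\quad\text{a.e.}
\]
Where $h>\frac12$, the right hand side is nonnegative, and it vanishes only if $v=0$ and $|u|>1$. Assume that $\sup h>\frac12$. Passing to a limit of translates, we may assume that the supremum is attained. By the strong maximum principle $h$ is constant, so $v\equiv0$. Then $u$ is a constant of modulus greater than $1$, which is absurd. Thus $h\leq\frac12$ and $|u|\leq2$. As $|g|\leq2$ on $[-2,2]$, the lemma follows from \eqref{conv} and $K>0$.
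\end{proof}

In the sequel $|u|<1$, so that $g'(u)>0$. We set $\Sigma:=\{u=0\}$, $\delta:=\dist(\cdot,\Sigma)$, $\nu:=\nabla u/|\nabla u|$, and we introduce the symmetric measure
\[
\dd\pi:=K(x-y)|\nabla w(x)||\nabla w(y)|\,\dd x\,\dd y .
\]
In integrals with respect to $\pi$ we write $\xi_x$ for $\xi(x)$. Differentiating \eqref{conv} gives
\begin{equation}\label{harm}
\int K(x-y)|\nabla w(y)|\,\nu_y\,\dd y=|\nabla u(x)|\,\nu_x .
\end{equation}

\begin{lemma}\label{basic}
If $\partial_nu>0$, then $u$ is stable. If $u$ is stable, the following hold.
\begin{itemize}
\item[(i)] For every bounded measurable $\xi$ with $\xi^2|\nabla w|\in L^1$,
\begin{equation}\label{sz}
\int\xi_x^2(1-\nu_x\cdot\nu_y)\,\dd\pi\leq\frac12\int(\xi_x-\xi_y)^2\,\dd\pi .
\end{equation}
\item[(ii)] If $u$ depends on two variables only, it is planar.
\item[(iii)] $\Sigma\neq\varnothing$, and for all $\gamma_0<\gamma$ and $j\geq1$ we have $1-|u|+|\nabla^ju|\leq Ce^{-\gamma_0\delta}$ and $2-|w|+|\nabla w|\leq Ce^{-2\gamma_0\delta}$.
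\end{itemize}
\end{lemma}

\begin{proof}
Stability means that $g'(u)\leq P$ as forms, or equivalently that the operator $\sqrt{g'(u)}\,P^{-1}\sqrt{g'(u)}$ has norm at most $1$ in $L^2$. If $\partial_nu>0$, this follows from Schur's test with the function $\sqrt{g'(u)}\,\partial_nu$.

(i) The bound on the norm reads $\int hK*h\leq\int h^2/g'(u)$. Take $h=\xi|\nabla w|$. By \eqref{harm} we get $\int\xi_x\xi_y\,\dd\pi\leq\int\xi_x^2\,\nu_x\cdot\nu_y\,\dd\pi$, which is \eqref{sz}.

(ii) The solution is stable in $\R^2$, where the right hand side of \eqref{sz} is at most $C\int|\nabla\xi|^2$. Logarithmic cutoffs show that $\nu$ is constant on $\{\nabla u\neq0\}$. So $u$ is a monotone function of one variable. Its limits are stable constants, and $0$ is unstable.

(iii) Let $v$ be a stable solution with $0\leq v\leq1$, and $a=\inf v$. If $a=0$, a limit of translates vanishes at a point, hence everywhere by \eqref{conv}, contrary to stability. So $a>0$, and $a\geq g(a)/2$ gives $v\equiv1$. This shows that $\Sigma\neq\varnothing$ and, by compactness, that $h:=1-|u|\to0$ as $\delta\to\infty$. Since $2-g(u)=(1-u)^2(2+u)$, we have $h\leq3K*h^2+Ce^{-\gamma_0\delta}$. Hence $S:=\sup he^{\gamma_0\min(\delta,t)}$ satisfies $S\leq\frac12S+C$, uniformly in $t$. The other bounds follow from interior estimates.
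\end{proof}

We next collect some facts about $U$ and $V:=g(U)$. The marginal $K_1(t):=\int_{\R^m}K(z,t)\dd z$ is the one-dimensional kernel. As $t\to\infty$ it is equivalent to a multiple of $e^{-\gamma t}$, or of $te^{-\gamma t}$ if $\beta=\sqrt8$. It also satisfies $K_1(t+s)\leq e^{\gamma|s|}K_1(t)$. Since $U'=K_1*V'$ and $V'\leq Ce^{-3\gamma|s|/2}$, the functions $U'$ and $K_1$ are comparable. We set
\[
\sigma:=\int_\R(2U''^2+\beta U'^2),\qquad T(t):=\frac1\sigma\int_\R V'(s)\big(1+U(s-t)\big)\dd s,\qquad\tau:=-T'.
\]
Then $\sigma\tau=K_1*V'*V'>0$, and by dominated convergence
\begin{equation}\label{tau}
\tau(t)\sim cK_1(t),\qquad \gamma T(t)\sim\tau(t),\qquad\text{as }t\to\infty.
\end{equation}
The radial kernel $J(z):=\iint K(z,s-t)V'(s)V'(t)\,\dd s\,\dd t$ on $\R^m$ satisfies
\begin{equation}\label{J}
\int_{\R^m}J(z)|z|^2\dd z=2m\sigma.
\end{equation}
Indeed $\widehat J(\xi)=\langle V',P_\xi^{-1}V'\rangle$, where $P_\xi=P_0+|\xi|^2(\beta-2\partial_s^2)+|\xi|^4$ and $P_0U'=V'$. Thus $\widehat J(\xi)=\widehat J(0)-\sigma|\xi|^2+O(|\xi|^4)$.

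For $\varphi(y,s)\in H^4(\R^m\times\R)$ and $h(y)\in H^2(\R^m)$, let
\[
\mathcal M(\varphi,h):=P\varphi-g'(U(s))\varphi-(2U'''-\beta U')h-U'\Delta h.
\]

\begin{lemma}\label{linear}
Let $\|f\|_j$ be the $H^j$ norm of $e^{-\epsilon_0\sqrt{1+|y|^2}}f$. If $\epsilon_0>0$ is small, then
$\|\varphi\|_3+\|h\|_1\leq C\|\mathcal M(\varphi,h)\|_0+C\|\varphi(\cdot,0)\|_4$.
\end{lemma}

\begin{proof}
Subtracting $\varphi(y,0)e^{-s^2}$, we may assume that $\varphi(\cdot,0)=0$. The commutator with the weight is bounded by $C\epsilon_0(\|\varphi\|_3+\|h\|_1)$, so it is enough to treat $\epsilon_0=0$.

Let $L_\xi=P_\xi-g'(U)$. The operator $L_0$ is nonnegative, with essential spectrum $[2,\infty)$. Its kernel is $\R U'$, because $L_0(\eta U')=0$ implies that
\[
\iint K_1(s-t)V'(s)V'(t)(\eta(s)-\eta(t))^2\dd s\,\dd t=0.
\]
Take the Fourier transform in $y$, and let $f$ be the transform of $\mathcal M(\varphi,h)$. Then $v:=\widehat\varphi+|\xi|^{-2}\widehat hU'$ solves $L_\xi v=f$, and
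\[
\widehat h=|\xi|^2v(0)/U'(0),\qquad\widehat\varphi=v-v(0)U'/U'(0).
\]
From $L_0\geq0$ we get $(\beta|\xi|^2+|\xi|^4)\|v\|_{L^2}\leq\|f\|_{L^2}$. For $|\xi|\geq1$, ellipticity gives $\sum_{j\leq4}|\xi|^{4-j}\|v\|_{H^j}\leq C\|f\|_{L^2}$, which suffices. For $|\xi|\leq1$ it gives $|\xi|^2\|v\|_{H^4}\leq C\|f\|_{L^2}$. This bounds $\widehat h$ and $L_0v$, hence also the component of $v$ orthogonal to $U'$, which determines $\widehat\varphi$.
\end{proof}

From now on, \emph{$u$ is stable and not planar}. At the regular points of $\Sigma$ we set $A:=-\dd\nu$ and $H:=\tr A$. Derivatives of functions on $\Sigma$ are tangential, and integrals over $\Sigma$ are taken with respect to area unless a measure is indicated. For $y\in\Sigma$ and $x\in\R^n$, let
\begin{gather*}
d(y):=\dist\big(y,\{y'\in\Sigma:\nabla u(y')\cdot\nabla u(y)\leq0\}\big),\\
b(y):=\min\big(|A(y)|^{-1},\tau(d(y))^{-1/2}\big),\qquad\rho(x):=\inf_{y\in\Sigma}\big(|x-y|+b(y)\big),
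\end{gather*}
with $b(y):=0$ if $\nabla u(y)=0$. If $b\equiv\infty$, then $\Sigma$ is a hyperplane, and $u$ is planar by Lemma \ref{basic} (iii) and (G). So $\rho$ is finite and $1$-Lipschitz.

Let $p\in\Sigma$, with $\rho=\rho(p)$ large. In $B_{\rho/2}(p)$ the set $\Sigma$ is embedded, with $|A|\leq2/\rho$. Therefore in $B_{c\rho}(p)$ it consists of ordered graphs over $T_p\Sigma$, which we call \emph{sheets}. Consecutive sheets have opposite orientations. Being disjoint, two sheets at distance $t$ make an angle $O(\sqrt{t/\rho})$.

Let $p_\pm$ be the nearest point to $p$ on the next sheet in the direction $\pm\nu(p)$, and $d_\pm:=|p-p_\pm|$. We set $d_\pm:=\infty$ if there is no such sheet in $B_{c\rho}(p)$. Thus $d=\min(d_+,d_-)$ when $d<c\rho$. With $\tau_\pm:=\tau(d_\pm)$ and $\bar\tau:=\tau_++\tau_-$, we have
\begin{equation}\label{gap}
e^{-\gamma d_\pm}\leq C\tau_\pm\leq C\rho^{-2},\qquad|\nabla d_\pm|\leq C\sqrt{d_\pm/\rho}.
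\end{equation}
Where $d_\pm/\rho$ is small, the map $p\mapsto p_\pm$ is injective. Its Jacobian and the ratio $d_\pm(p_\pm)/d_\pm(p)$ are $1+O(d_\pm/\rho)$.

By compactness and (G), $u(p+x)-U(\nu(p)\cdot x)\to0$ in $C^\infty_{\rm loc}$ as $\rho(p)\to\infty$. In particular, all the derivatives of $A$ are bounded where $\rho$ is large. We use the following notation, uniformly as $\rho\to\infty$.
\begin{itemize}
\item $L:=\log^2\rho$, and $\cA(p)$ is the mean of $|A|^2$ over the geodesic ball of centre $p$ and radius $50L$.
\item $\cR$ stands for any quantity bounded by $o(1)(\cA+\bar\tau)+O(\rho^{-\infty})$. In particular $\cR=o(\rho^{-2})$.
\item $X\la Y$ means that $X\leq C_{\epsilon,N}(\rho^\epsilon Y+\rho^{-N})$ for all $\epsilon,N>0$.
\end{itemize}
The relation $\la$ ignores powers of $L$, and for bounded $Y$ it holds as soon as $X\leq C_\epsilon Y^{1-\epsilon}$ for all $\epsilon$. So we may use Lemma \ref{basic} (iii) with $\gamma_0=\gamma$ in such estimates. Likewise, by interpolation, if all the derivatives of a function are bounded, its local $C^j$ and $H^j$ norms are $\la$ its $L^2$ norm.

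\begin{lemma}\label{mean}
Where $\rho$ is large,
\begin{equation}\label{toda}
|H-T(d_-)+T(d_+)|+|\nabla H|+|\nabla^2H|\la\rho^{-1/4}(\cA+\bar\tau).
\end{equation}
Let $\ell_\pm=\min(d_\pm,L)$ and $\lambda(s)=e^{-\gamma(\ell_+-s)}+e^{-\gamma(\ell_-+s)}$. For $s\in I:=[-\frac{\ell_-}2-1,\frac{\ell_+}2+1]$, the error $X:=|\nabla u(p+s\nu(p))-U'(s)\nu(p)|$ satisfies
\begin{equation}\label{grad}
X\la\cA+\bar\tau+\lambda(s),\qquad\big(X-o(1)U'(s)\big)_+\la\lambda(s).
\end{equation}
\end{lemma}

\begin{proof}
We use Fermi coordinates $(y,s)$ about the sheet of $p$, where $y$ is the graph coordinate of the foot point, in the box $|y|,|s|\leq10L$. On this box $|\nabla^jA|^2\la\cA$, where $\cA$, $\bar\tau$ and $d_\pm$ are evaluated at $p$. The metric with its derivatives is Euclidean up to errors $\la\rho^{-1}$. The measure $K(x-x')\dd x'$ equals $K(y-y',s-s')\dd y'\dd s'$ up to a relative error $\la\rho^{-1}$. The estimates below hold in the box of size $5L$.

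Let $\eta(s)$ be a cutoff equal to $1$ on $I$ and supported in its $1$-neighbourhood. On $\supp\eta$,
\begin{equation}\label{lam}
\lambda\leq C\rho^{-1},\qquad\lambda^2\leq C\lambda e^{-\gamma|s|}\la\bar\tau.
\end{equation}
Set $G:=\eta w+2(1-\eta)\sgn s$ in the box and $G:=0$ outside, and
\[
E:=K*(w-G),\qquad\varphi:=K*G-U(s)=u-U(s)-E.
\]
Here $E$ is the field created by the other sheets. Lemma \ref{basic} (iii) gives $|w-G|\la\min(1,\lambda)$, hence $|E|+|\nabla E|\la\lambda$. We have $\varphi=o(1)$, since $G-V(s)=o(1)$. Moreover $\varphi(y,0)=-E(y,0)$, and $\varphi=O(\rho^{-\infty})$ for $|s|\geq2L$.

From $-\Delta s=\tr A(1-sA)^{-1}=H+s|A|^2+\dots$ we obtain
\[
P\big(U(s)\big)=V-(2U'''-\beta U')H-U'\Delta_yH-f_0-f_1,
\]
where $f_0$ collects the terms linear in $s|A|^2$. So $f_0$ is odd in $s$ and $|f_0|\la\cA$, while $|f_1|\la\rho^{-1}(\cA+\sum_{j\leq2}|\nabla^jH|)$. Expanding $G-V$, we get, with the flat operator $\mathcal M$,
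\begin{equation}\label{phieq}
\mathcal M(\varphi,H)=\mathcal I(E)+f_0+f_1+f_2+O(\varphi^2),
\end{equation}
where $|f_2|\la\rho^{-1}\sum_{j\leq4}|\nabla^j\varphi|$ and
\[
\mathcal I(E):=\eta\big(g(U+E)-V\big)+(1-\eta)(2\sgn s-V).
\]
By \eqref{lam}, $|\mathcal I(E)|\la\bar\tau$. We cut off $\varphi$ and $H$ at distance $4L$, which produces errors $O(\rho^{-\infty})$ in the weighted norms, and apply Lemma \ref{linear}. The terms containing $\varphi$ and $H$ on the right hand side are absorbed, by interpolation and because $\varphi=o(1)$. Thus
\begin{equation}\label{first}
\|\varphi\|_j+\|H\|_j\la\cA+\bar\tau\quad\text{for all }j.
\end{equation}
This gives the first estimate in \eqref{grad}. For the second one, write $\nabla u=\nabla E+K*\nabla G$, and note that $|\nabla G-V'(s)\nu(p)|\leq o(1)e^{-4\gamma|s|/3}$ and $K_1*e^{-4\gamma|\cdot|/3}\leq CU'$.

Applying \eqref{first} at all nearby points of $\Sigma$, we get $\big||u|-U(\delta)\big|\la\rho^{-1}$ in the box, and hence $|\varphi|\la\rho^{-1}$. We claim that
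\begin{equation}\label{field}
|E-\bar E|\la\rho^{-1/4}\lambda\ \text{ on }\supp\eta,\quad\text{where }\bar E(s):=-U(s+d_-)-U(s-d_+).
\end{equation}
Indeed, $\bar E=K_1*\bar h$ with $\bar h=-V(s+d_-)-V(s-d_+)$. Consider the side $s\geq0$. If $d_+>L$, its contribution to \eqref{field} is $O(\rho^{-\infty})$. Otherwise, let $t=\frac1{4\gamma}\log\rho$.
\begin{itemize}
\item For $s\leq d_+-t$, we have $|w-G|+|\bar h|\la\lambda^2\leq C\rho^{-1/4}\lambda$.
\item For $|s-d_+|\leq t$, the distance to the next sheet is $|s-d_+|$ up to an error $\la\rho^{-1/2}$. So $|w-G-\bar h|\la\rho^{-1/2}\leq\rho^{-1/4}\lambda$.
\item For $s\geq d_++t$, we have $\rho^{-1/4}\lambda\geq1$.
\end{itemize}
Thus $|w-G-\bar h|\la\min(1,\rho^{-1/4}\lambda)$. The other side is similar, and \eqref{field} follows by convolution. In particular $|\mathcal I(E)-\mathcal I(\bar E)|\la\rho^{-1/4}\bar\tau$.

By the Fredholm alternative, there are $\bar\varphi(s)\in H^4(\R)$ and $\bar H\in\R$ such that $\mathcal M(\bar\varphi,\bar H)=\mathcal I(\bar E)$ and $\bar\varphi(0)=-\bar E(0)$. Multiplying by $U'$, we find that $\sigma\bar H=\int\mathcal I(\bar E)U'$. Up to an error $\la\rho^{-1}\bar\tau$, this is $\int V'\bar E=\sigma(T(d_-)-T(d_+))$. Finally, subtract this equation from \eqref{phieq} and take the even part in $s$, which removes $f_0$. Lemma \ref{linear} and \eqref{first} give $\|H-\bar H\|_1\la\rho^{-1/4}(\cA+\bar\tau)$, and \eqref{toda} follows by interpolation.
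\end{proof}

We record two consequences. First, by Simons' identity $\Delta A=\nabla^2H+A*A*A$ and interior estimates at scale $L$,
\begin{equation}\label{dA}
\sup|\nabla A|^2=\cR(p)\quad\text{on the geodesic ball of centre $p$ and radius }2L.
\end{equation}
Second, let $h$ be the distance to the sheet of $p_\pm$. At $p$ we have $\Delta_{\R^n}h\leq\mp H(p_\pm)$, $|\nabla^2h(\nu,\nu)|\leq C\rho^{-1}|\nabla d_\pm|^2$ and $\mp\nu\cdot\nabla h\in[0,1]$. By \eqref{toda} and \eqref{tau}, where $d_\pm/\rho$ is small,
\begin{equation}\label{lapd}
\Delta d_\pm\leq\frac2\gamma\tau_\pm+\frac C\rho|\nabla d_\pm|^2+\cR(p)+\cR(p_\pm).
\end{equation}

We now transfer \eqref{sz} to $\Sigma$. Let $\Pi$ be the nearest point projection onto $\Sigma$, which is defined a.e., and let $\er_x:=|\nu(x)-\nu(\Pi x)|$. Disintegrating $\pi$ with respect to $p=\Pi x$, we obtain the measures
\[
\dd\pi_p=K(x-y)|\nabla w(x)||\nabla w(y)|\det(1-sA)\,\dd s\,\dd y,\qquad x=p+s\nu(p),\ \Pi x=p.
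\]
Up to a mass $O(\rho^{-\infty})$, $\pi_p$ is carried by the pairs with $\delta(x),\delta(y),|x-y|\leq L/3$. We split this part as $\pi'_p+\pi''_p$, according to whether $\Pi y$ lies on the sheet of $p$ or on another sheet.

\begin{lemma}\label{fibre}
\begin{itemize}
\item[(i)] The image of $\pi_p'$ under $z=\exp_p^{-1}(\Pi y)$ has density $J+o(1)\widetilde J$, where $\widetilde J$ is a fixed radial function with finite moments.
\item[(ii)] Up to $O(\rho^{-\infty})$, the measure $\pi''_p$ gives the mass $(\sigma+o(1))\tau_\pm$ to the sheet of $p_\pm$, and $O(\bar\tau/\rho)$ to the remaining sheets. Moreover
\[
\int\big(\er_x+\er_y+|\nu_x+\nu_y|\big)\dd\pi''_p\leq C\rho^{-1/5}\bar\tau+O(\rho^{-\infty}).
\]
\item[(iii)] $\int(\er_x^2+\er_y^2)\dd\pi_p=\cR$, and $\pi'_p\{\er_x+\er_y\geq\frac18\}\la\bar\tau^{3/2}$.
\item[(iv)] $\int(1-\nu_x\cdot\nu_y)\dd\pi_p=\sigma(|A|^2+2\bar\tau)+\cR$.
\end{itemize}
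\end{lemma}

\begin{proof}
In the box we have $|\nabla w|=V'(\delta)+o(1)e^{-4\gamma\delta/3}$. This gives (i), with $\widetilde J=(1+|z|)\iint K(z,s-t)e^{-4\gamma(|s|+|t|)/3}\dd s\,\dd t$. The other sheets in the box lie within $o(1)$ of planes $\{s=s_i\}$, spaced by at least $\frac2\gamma\log\rho-C$, and
\[
\iint K_1(s-t)e^{-5\gamma(|s|+|t-s_i|)/4}\dd s\,\dd t\leq CK_1(s_i).
\]
So the masses in (ii) follow from $\sigma\tau=K_1*V'*V'$. By \eqref{grad}, $\er\leq2X/U'\la\rho^{-1}e^{\gamma\delta}$, hence $\er\leq C\rho^{-1/5}e^{\gamma\delta/4}$. Together with $|\nabla w|\leq Ce^{-3\gamma\delta/2}$ and the bound on the angle between sheets, this proves (ii).

Since also $|\nabla u|\er\leq2X$, we have $|\nabla w|\er^2\la X^2$. Integration in the other variable gives a factor $\la e^{-\gamma|s|}$, and $X^2e^{-\gamma|s|}\la\rho^{-1}(\cA+\bar\tau)$ by \eqref{lam}. With (ii), this is the first part of (iii). If $\er\geq\frac1{16}$, the second estimate in \eqref{grad} gives $U'(s)\la\lambda(s)$, so that $e^{-2\gamma|s|}\la\bar\tau$. The density of $\pi'_p$ in $s$ is $\la e^{-3\gamma|s|}$, whence the second part.

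Finally $1-\nu_x\cdot\nu_y=\frac12|\nu_x-\nu_y|^2$. If $\nu$ is replaced by $\nu\circ\Pi$, then (iv) follows from (i), (ii), \eqref{J} and \eqref{dA}. By (iii) and Cauchy-Schwarz, the replacement costs $\cR$.
\end{proof}

We say that a bounded function $F\geq0$ on $\Sigma$ is \emph{slow} if $|\nabla F|\leq C\rho^{-1/10}F+C\rho^{-100}$ where $\rho$ is large. Then $F=(1+o(1))F(p)+O(\rho^{-99})$ within geodesic distance $50L$ of $p$. We fix $M:=1000$. If $f\geq0$ is bounded and $|\nabla f|\leq C\rho^{-1/4}$, then $f^M$ is slow. Let
\[
\mathcal G(F):=|A|^2F^2+\frac12\sum_\pm\tau_\pm(F+F_\pm)^2,\qquad F_\pm(p):=F(p_\pm).
\]

\begin{lemma}\label{reduced}
Let $F$ be slow, with compact support in $\{\rho\geq\rho_1\}$. Then, as $\rho_1\to\infty$,
\[
\int\mathcal G(F)\leq(1+o(1))\int|\nabla F|^2+\int\cR F^2+C\int_{\{\dist(\cdot,\supp F)\leq\sqrt\rho\}}\rho^{-50}.
\]
\end{lemma}

\begin{proof}
Take $\xi=F\circ\Pi$ in \eqref{sz}. The left hand side is given by Lemma \ref{fibre} (iv). On the right hand side, $\pi_p'$ contributes at most $(\sigma+o(1))\int|\nabla F|^2$. This follows from Cauchy-Schwarz along geodesics, the invariance of the Liouville measure, and \eqref{J}. Up to admissible errors, the adjacent sheets contribute $\frac\sigma2\sum_\pm\int\tau_\pm(F-F_\pm)^2$. For the remaining pairs we use $(\xi_x-\xi_y)^2\leq\xi_x^2+\xi_y^2$ and the symmetry of $\pi$, so they only contribute errors. To conclude, note that
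\[
2F^2-\tfrac12(F-F_\pm)^2=\tfrac12(F+F_\pm)^2+F^2-F_\pm^2,
\]
and that the change of variables $p\mapsto p_\pm$ turns $\int\tau_\pm F_\pm^2$ into $(1+o(1))\int\tau_\pm F^2$, up to the last error term.
\end{proof}

A sequence $y_j\in\Sigma$ is called \emph{critical} if $b_j:=b(y_j)$ is finite, $b_j\to\infty$, and $b\geq b_j/2$ on $\Sigma\cap B_{jb_j}(y_j)$. Consider the property
\begin{itemize}
\item[(F)] For every critical sequence, the second fundamental form of $(\Sigma-y_j)/b_j$ tends to $0$ locally uniformly.
\end{itemize}

\begin{lemma}\label{curv}
If $n\leq7$, then {\rm(F)} holds. If $n\leq8$ and {\rm(F)} holds, there is no critical sequence.
\end{lemma}

\begin{proof}
The rescaled hypersurfaces have bounded curvature, and $H\to0$ in $C^1$ by \eqref{toda}. Their pointed $C^2$ limits, at any bounded sequence of base points, are complete two-sided minimal immersions. They are stable by Lemma \ref{reduced}, applied to functions $f^M$ with $f$ Lipschitz. So (F) follows from (B).

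Now assume (F) and let $y_j$ be critical. For large $j$ we have $\tau(d_j)=b_j^{-2}$, where $d_j:=d(y_j)$. After rescaling, the sheet $\Gamma$ of $y_j$ and the nearest sheet $\Gamma'$ converge to the same hyperplane. They remain consecutive on compact sets, since a sheet between them would continue as a graph up to $y_j$. On $\Gamma$, let $\tilde d$ be the unscaled distance to $\Gamma'$, and set
\[
f:=e^{-3\gamma(\tilde d-d_j)/2},\qquad\tilde\tau:=b_j^2\tau(\tilde d).
\]
Then $f(0)=1$, and $cf^{2/3}\leq\tilde\tau\leq C$ by \eqref{tau}. In the rescaled variables, \eqref{lapd} gives
\begin{equation}\label{farina}
\Delta f^2\geq(4-o(1))|\nabla f|^2-(6\tilde\tau+o(1))f^2.
\end{equation}
Let $\eta=(1-|x|/S)_+^M$. The function $f\eta$ is slow by \eqref{gap}. We copy it onto $\Gamma'$ by vertical projection, and Lemma \ref{reduced} gives
\[
2\int_\Gamma\tilde\tau f^2\eta^2\leq(1+o(1))\int_\Gamma|\nabla(f\eta)|^2+o(1).
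\]
Since $\frac64<2$, combining this with \eqref{farina} tested against $\eta^2$, we get $\int\tilde\tau f^2\eta^2\leq C\int f^2|\nabla\eta|^2+o(1)$. By Young's inequality, $\int f^{8/3}\eta^2\leq CS^{m-8}+o(1)$. On the other hand $\Delta f^2\geq-Cf^2$, so $\int_{\Gamma\cap B_1}f^2\geq c$ by the mean value inequality. As $m\leq7$, this is a contradiction for large $S$.
\end{proof}

\section{Properties of the set $Z$}\label{sec3}

In this section we assume (F). By Lemma \ref{curv} there is $\Lambda$ such that, if $\Lambda\leq b(y)<\infty$, some $y'\in\Sigma\cap B_{\Lambda b(y)}(y)$ satisfies $b(y')<b(y)/2$. We fix a large $\rho_0\geq\Lambda$, set $\Sigma_0:=\Sigma\cap\{\rho>\rho_0\}$, and let $Z$ be a maximal $1$-separated subset of $\Sigma\setminus\Sigma_0$. Iterating the previous property, we see that $Z\neq\varnothing$ and
\begin{equation}\label{dist}
\rho-\rho_0\leq\dist(\cdot,Z)\leq C\rho\quad\text{on }\Sigma_0.
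\end{equation}
We introduce the measures
\[
\mu:=\mathcal H^m|_{\Sigma_0}+\mathcal H^0|_Z,\qquad q:=(|A|^2+\bar\tau)\mathcal H^m|_{\Sigma_0}+\mathcal H^0|_Z.
\]
Both are uniformly bounded on unit balls.

A \emph{cutoff of scale $R$}, with $R$ large, is a function $\zeta=f^M$ on $\R^n$, where $0\leq f\leq C$, $\Lip f\leq R^{-0.99}$, and $\supp f\subset B_{CR}(z_0)$ for some $z_0\in Z$. We write
\[
\zeta_1:=(\Lip f)f^{M-1},\qquad\cZ:=\sum_{z\in Z}\zeta(z)^2.
\]
On each ball of radius $R^{0.97}$, either $\zeta+\zeta_1\leq CR^{-10}$, or else $\zeta_1\leq R^{-0.98}\zeta$ and $\zeta$, $\zeta_1$ are constant up to a factor $1+o(1)$. In particular, by \eqref{dist},
\begin{equation}\label{count}
\int_{\{\rho\leq t\}}\zeta^2\dd\mu\leq Ct^n\cZ+CR^{-12}\quad\text{for }1\leq t\leq R^{0.96}.
\end{equation}
Given $\rho_1\gg\rho_0$, we let $\chi:=\min(1,(\rho/\rho_1-1)_+)^M$, which is slow uniformly in $\rho_1$. The scale $R$ is always chosen after all the other parameters.

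\begin{lemma}\label{weighted}
Let $\epsilon>0$ and let $F$ be slow. The following hold, up to additive errors $O(R^{-2})$, if $\rho_1$ is large in terms of $\epsilon$ and of the constants in the definition of slowness.
\begin{itemize}
\item[(i)] If $F=0$ on $\{\rho\leq\rho_1\}$, then $\int|\cR|F^2\zeta^2\leq\epsilon\int F^2\zeta^2\dd q+\epsilon\cZ$, and
\[
\int F^2\zeta^2\dd q\leq C\int\big(\zeta^2|\nabla F|^2+F^2\zeta_1^2\big)+\epsilon\cZ.
\]
\item[(ii)] If $F=1$ on $\{\rho\leq4\rho_1\}$, then, with $c>0$ independent of $\epsilon$ and $\rho_1$,
\[
c\cZ+(1-\epsilon)\int\chi^2\zeta^2\mathcal G(F)\leq\int\zeta^2|\nabla F|^2+C_\epsilon\int F^2\zeta_1^2\dd\mu.
\]
\end{itemize}
\end{lemma}

\begin{proof}
For a unit vector $e$, let $\nu':=\nu-(\nu\cdot e)e$. Uniformly in $e$ and $z\in Z$,
\begin{equation}\label{badgain}
\int_{\{x\in B_1(z)\}}(1-\nu_x\cdot\nu_y)\dd\pi\geq\int_{\{x\in B_1(z)\}}\big(|\nu_x'||\nu_y'|-\nu'_x\cdot\nu'_y\big)\dd\pi\geq c.
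\end{equation}
Otherwise, the second integral vanishes for a limit of translates $u(z_j+\cdot)$. By analyticity and $K>0$, the part of its gradient orthogonal to $e$ then has a fixed direction or vanishes identically. So the limit is planar by Lemma \ref{basic} (ii), contrary to $\rho(z_j)\leq\rho_0$.

By \eqref{count}, $\int_{\{\rho\geq\rho_1/2\}}\rho^{-50}\zeta^2\leq C\rho_1^{-1}\cZ+O(R^{-2})$. The first inequality in (i) follows from this and Fubini's theorem, because $F$ is slow.

For the other two, take $\xi=\zeta\,F\circ\Pi$ in \eqref{sz}, and use
\[
(\xi_x-\xi_y)^2\leq(1+\tfrac\epsilon{10})\zeta_y^2\big(F(\Pi x)-F(\Pi y)\big)^2+C_\epsilon F(\Pi x)^2(\zeta_x-\zeta_y)^2.
\]
By the exponential decay of $K$ and $\nabla w$, the last term contributes at most $C_\epsilon\int F^2\zeta_1^2\dd\mu$. The rest is evaluated as in Lemma \ref{reduced}, and the remainders are absorbed by the first inequality in (i). In case (ii), the integrand on the left of \eqref{sz} being nonnegative, we first multiply it by $\chi(\Pi x)^2+1_{\{\dist(x,Z)<1\}}\leq1$. The second summand gives $c\cZ$ by \eqref{badgain}.
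\end{proof}

With $F=1$, we obtain in particular
\begin{equation}\label{L2}
\int\zeta^2\dd q\leq C\int\zeta_1^2\dd\mu+O(R^{-2}).
\end{equation}

Let $c_0>0$ be small, and let $\bar\rho$ be a smooth function with $c_0\rho\leq\bar\rho\leq2c_0\rho$ and $|\nabla\bar\rho|+\rho|\nabla^2\bar\rho|\leq C$ on $\{\rho>0\}$. We set $r:=\min(d,\bar\rho)$ on $\Sigma_0$, and $r:=0$ on $\Sigma\setminus\Sigma_0$. The next lemma is the upper bound announced in the introduction.

\begin{lemma}\label{upper}
There are $C$ and $D_0$ such that, if $D\geq D_0$, $R\geq R(D)$ and $\cZ\geq1$, then
\[
\int_{\{r\leq2D\}}\zeta^2\dd q+D^{-2}\int_{\{D\leq r\leq2D\}}\zeta^2|\nabla r|^2\leq CD^{m-2}\cZ.
\]
\end{lemma}

\begin{proof}
Let $p_*$ be the nearer of the points $p_\pm$. By \eqref{lapd}, and since $r$ is a minimum of smooth functions and $c_0$ is small, we have in the sense of distributions, where $\rho$ is large,
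\begin{equation}\label{lapr}
\Delta r-\frac{|\nabla r|^2}{2r}\leq\Big(\frac2\gamma\tau(d)+\cR(p)+\cR(p_*)\Big)1_{\{d<\bar\rho\}}+\frac C\rho1_{\{d\geq\bar\rho\}}.
\end{equation}
Let $\Theta$ be continuous, with $\Theta=1$ on $[0,D]$, $\Theta'=-\Theta/D$ on $(D,D^2)$, and $\Theta'=-\frac74\gamma\Theta$ on $(D^2,\infty)$. Set $\Phi(t):=t^{-1/2}\int_t^\infty s^{1/2}\Theta'(s)^2\dd s$. For large $D$ and $t\geq1$, a direct computation gives
\[
-\Phi'-\frac\Phi{2t}=\Theta'^2,\qquad\Phi\leq\frac9{10}\gamma\Theta^2,\qquad\Phi\leq C(Dt)^{-1/2}e^{-t/D}.
\]

The function $F:=\Theta(r)$ is slow, uniformly in $D$. Indeed, if $r\leq\rho^{1/2}$, then $|\nabla r|\leq C\rho^{-1/4}$. If $D\geq\rho^{1/4}$, we use $|\Theta'|\leq\Theta/D+Ce^{-D}$. In the remaining case $F\leq e^{1-\rho^{1/4}}$. By \eqref{gap} we also have $F^2\leq C_D(1+\rho)^{-7}$. Since $n\leq8$, \eqref{count} gives
\begin{equation}\label{tail}
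\int F^2\zeta_1^2\dd\mu\leq C_DR^{-1.96}\big(R^{0.96}\cZ+R^{8-6.72}\big)=o(\cZ)\quad\text{as }R\to\infty.
\end{equation}

We test \eqref{lapr} against $\Phi(r)\chi^2\zeta^2$, with $D\gg\rho_1$. The left hand side produces $\int\zeta^2|\nabla F|^2$, and the other terms are estimated as follows.
\begin{itemize}
\item The term containing $\nabla\chi$ is at most $C\cZ$.
\item The term containing $\nabla\zeta$ is $o(\cZ)$ on $\{r\leq D\}$, where $\rho\leq C_D$. On $\{r>D\}$ it is at most $\epsilon\int\zeta^2|\nabla F|^2+o(\cZ)$, by Cauchy-Schwarz and \eqref{tail}.
\item Where $d<\bar\rho$ we have $r(p_*)\leq r(p)$, so $F(p_*)\geq F(p)$. After the change of variables $p\mapsto p_*$, Lemma \ref{weighted} (i) bounds the remainders by $\epsilon\int\chi^2F^2\zeta^2\dd q+C\cZ$.
\item The set $\{d\geq\bar\rho,\ t\leq\rho\leq2t\}$ has area at most $Ct^m$ in each ball $B_{Ct}(z)$. By \eqref{dist}, the last term of \eqref{lapr} contributes at most
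\[
C\cZ\sum_{t\text{ dyadic}}t^{m-1}(Dt)^{-1/2}e^{-c_0t/D}+o(1)\leq CD^{m-2}\cZ.
\]
\end{itemize}
Altogether,
\[
(1-\epsilon)\int\zeta^2|\nabla F|^2\leq\frac95\int\chi^2\zeta^2\tau(d)F^2+\epsilon\int\chi^2F^2\zeta^2\dd q+CD^{m-2}\cZ.
\]
On the other hand, $F(p_*)\geq F(p)$ gives $\mathcal G(F)\geq(|A|^2+2\tau(d))F^2-O(\rho^{-\infty})$, and $\bar\tau\leq C\tau(d)$. Since $\frac95<2$, Lemma \ref{weighted} (ii) with $\epsilon$ small shows that $\int\chi^2F^2\zeta^2\dd q$ and $\int\zeta^2|\nabla F|^2$ are at most $CD^{m-2}\cZ$.
\end{proof}

On $\{t\leq\rho\leq2t\}$ we have $\bar\tau=O(t^{-\infty})$ unless $r\leq\log^2t$. Summing over dyadic $t$, we deduce that for every $\rho_2$, if $R\geq R(\rho_2)$ and $\cZ\geq1$,
\begin{equation}\label{sumtau}
\int_{\{\rho_0<\rho\leq\rho_2\}}\rho^{-1/10}\bar\tau\zeta^2\leq C\cZ,\quad\text{with $C$ independent of }\rho_2.
\end{equation}

The next two lemmas show that a point of $Z$ is visible at all large scales. For a unit vector $e$, we call $\omega:=|\nu'|=|\nu-(\nu\cdot e)e|$ the \emph{tilt}.

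\begin{lemma}\label{tilt}
There are $k_0,c>0$ such that, for all $z_0\in Z$, all $e$ and all large $R$,
\[
\mu\big(B_R(z_0)\cap(Z\cup\{\omega>k_0\})\big)\geq cR^m.
\]
\end{lemma}

\begin{proof}
Let $\zeta$ be a cutoff of scale $R$ with $\zeta(z_0)=1$, and set
\[
\cT:=\cZ+\int_{\Sigma_0\cap\{\omega>1/4\}}\zeta^2\dd q\geq1.
\]
We shall choose $\rho_1$ large, then $k$ small, then $\rho_2$ large.

\emph{Step 1.} Let $v$ be a smooth nondecreasing function of $\omega$, equal to $1-|\nu\cdot e|$ for $\omega\leq\frac14$, and constant for $\omega\geq\frac12$. Since $\Delta\nu=-|A|^2\nu-\nabla H$,
\[
\Delta v\geq-C|A|^21_{\{\omega>1/4\}}-C|\nabla H|\quad\text{on }\Sigma_0.
\]
Given $l\geq0$, we test this against $(v-l)_+^{2M-1}\chi^2\zeta^2$. By \eqref{toda} and Young's inequality, $(v-l)_+^{2M-1}|\nabla H|\leq\cR(v-l)_+^{2M}+C\rho^{-50}$. The function $F_l:=(v-l)_+^M\chi$ is slow, so the two inequalities of Lemma \ref{weighted} (i) give, uniformly in $l$,
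\begin{equation}\label{cacc}
\int\zeta^2|\nabla F_l|^2+\int F_l^2\zeta^2\dd q\leq C\cT+C\int F_l^2\zeta_1^2.
\end{equation}

\emph{Step 2.} We claim that
\begin{equation}\label{top}
\cT\leq C\int_{Z\cup\{\omega>k/4\}}\zeta_1^2\dd\mu.
\end{equation}
Let $\psi$ be smooth, positive, even and $1$-homogeneous on $\R^n\setminus\{0\}$, with $\psi(a)=|a\cdot e|$ on the two cones $\{|a'|\leq|a|/2\}$. Set $\phi(a):=(|a'|-k\psi(a))_+$ and $\phi_x:=\phi(\nu_x)$. Where $\phi_x>0$, let
\[
B:=\phi_y-\nabla\phi(\nu_x)\cdot\nu_y.
\]
By \eqref{harm} and homogeneity, $\nabla\phi(\nu_x)\cdot\nu_y$ and $\phi_x\nu_x\cdot\nu_y$ have the same integral in $y$. So \eqref{sz} with $\xi=\eta\phi(\nu)$ becomes
\begin{equation}\label{breg}
\int\eta_x^2\phi_xB\,\dd\pi\leq\frac12\int\phi_x\phi_y(\eta_x-\eta_y)^2\dd\pi.
\end{equation}
Let $B_0:=\omega_y-\nu_x'\cdot\nu_y'/\omega_x\geq0$. We have
\begin{equation}\label{B}
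B\geq B_0-Ck|\nu_x-\nu_y|^2,\qquad B\geq-C|\nu_x+\nu_y|,
\end{equation}
and $B\geq0$ if $\nu_x$ and $\nu_y$ lie in the same cone, because $\psi$ is linear there. We take $\eta=\zeta\,1_\Omega\circ\Pi$, where $\Omega:=\Sigma\cap(\{\rho\leq\rho_2\}\cup\{\omega>k/2\})$, and estimate the left hand side of \eqref{breg} according to the position of $p=\Pi x$.

The points with $\rho(p)\leq2\rho_1$ lose at most $C(\rho_1)k\cZ$, by \eqref{B}. By \eqref{badgain}, the term $B_0$ contributes at least $c\cZ$ on $\{\dist(x,Z)<1\}$.

Where $\rho(p)\geq\rho_1$ and $\omega(p)\geq\frac18$, we have for small $k$
\[
\phi_xB_0\geq\tfrac14\big(|\nu'_x-\nu'_y|^2-(\omega_x-\omega_y)^2\big)-C\er_x^2.
\]
Let $e_1$ be the normalized tangential part of $e$, so that $|\nabla\nu'|^2-|\nabla\omega|^2=|A|^2-|Ae_1|^2$. As in Lemma \ref{fibre} (iv),
\[
\int\phi_xB_0\,\dd\pi_p\geq\frac\sigma2\big(|A|^2-|Ae_1|^2+2\omega^2\bar\tau\big)+\cR\geq c(|A|^2+\bar\tau)+\cR.
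\]
Here we used $|A|^2\leq C(|A|^2-|Ae_1|^2+H^2)$ and $H^2=\cR$. We multiply this bound by the square of a slow cutoff equal to $1$ on $\{\rho\geq2\rho_1,\ \omega\geq\frac14\}$, and absorb $\cR$ by Lemma \ref{weighted} (i). On that set the loss in \eqref{B} is at most $Ck(|A|^2+\bar\tau+\cR)$, which is also absorbed.

Where $\rho(p)\geq2\rho_1$ and $\omega(p)\leq\frac14$, a pair counted by $\pi_p'$ can have $B<0$ only if $\er_x+\er_y\geq\frac18$. By \eqref{B} and Lemma \ref{fibre} (ii), (iii), the loss is at most
\[
C\min(k,\rho^{-1/5})\bar\tau+O(\rho^{-\infty}).
\]
By \eqref{sumtau}, the first term adds up to at most $C\sqrt k\,\cZ$ over $\{\rho\leq\rho_2\}$. For $p\in\Omega$ with $\rho>\rho_2$, we have $\omega>k/2$, and the loss is $\cR$.

We turn to the right hand side of \eqref{breg}. The pairs with $\Pi x,\Pi y\in\Omega$ contribute at most $C(\rho_2)\int_{Z\cup\{\omega>k/2\}}\zeta_1^2\dd\mu+o(1)$. If $\Pi x\in\Omega$, $\Pi y\notin\Omega$ and $\phi_y>0$, then $\er_y\geq k/4$. By Lemma \ref{fibre} (iii) these pairs have $\pi_p$-mass $k^{-2}\cR$. Their mass is $O(e^{-c\rho_2})$ when $\rho(p)\leq\rho_2/2$.

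Consequently, once $\rho_1$ and $k$ are fixed, for every $\epsilon>0$ we can choose $\rho_2$ so that
\[
\cT\leq C(\rho_2)\int_{Z\cup\{\omega>k/2\}}\zeta_1^2\dd\mu+\epsilon\int_{\{\omega>k/3\}}\chi^2\zeta^2\dd q.
\]
By \eqref{cacc} with $l=v(k/4)$, the last integral is at most $C_k(\cT+\int_{\{\omega>k/4\}}\zeta_1^2\dd\mu)$, where $C_k$ does not depend on $\rho_2$. This proves \eqref{top}.

\emph{Step 3.} Let $k_0=k/8$, $R_j=(1+2^{-j})R/2$ and $l_j=v(k/4)-2^{-j}(v(k/4)-v(k_0))$. Set
\[
a_j:=R^{-m}\mu\big(B_{R_j}(z_0)\cap(Z\cup\{v>l_j\})\big)\geq R^{-m}.
\]
For $j=O(\log\log R)$ there is a cutoff of scale $R$, equal to $1$ on $B_{R_{j+1}}(z_0)$ and vanishing outside $B_{R_j}(z_0)$, with $\zeta_1\leq C2^j/R$. By \eqref{top}, $\cT\leq C4^jR^{m-2}a_j$. By \eqref{cacc} and the Michael-Simon inequality \cite{ms},
\[
\Big(\int(F_{l_j}\zeta)^{\frac{2m}{m-2}}\Big)^{\frac{m-2}m}\leq C\int\big(|\nabla(F_{l_j}\zeta)|^2+H^2F_{l_j}^2\zeta^2\big)\leq C4^jR^{m-2}a_j.
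\]
The part of $B_{R_{j+1}}(z_0)$ where $\chi<1$ has measure at most $C\cT$. Thus, if $a_0\leq1$,
\[
a_{j+1}\leq C^{j+1}\big(a_j^{m/(m-2)}+R^{-2}a_j\big)\leq 2C^{j+1}a_j^{1+2/m}.
\]
If $a_0$ were small, we would reach $a_j<R^{-m}$ after $O(\log\log R)$ steps, which is impossible.
\end{proof}

\begin{lemma}\label{lower}
For all $z\in Z$ and all large $R$, we have $q(B_R(z))\geq cR^{m-2}$.
\end{lemma}

\begin{proof}
Let $\epsilon=k_0/100$ and $\Lambda\gg1/k_0$. Suppose that $q(B_{2\Lambda R}(z))=o(R^{m-2})$ along a sequence with $R\to\infty$. Translate $z$ to $0$ and rescale by $R$. On the rescaled $\Sigma_0$, the function $h:=|A|+R1_{\{\rho\leq2\rho_0\}}$ satisfies $\int_{B_\Lambda}h^2\to0$. Along a curve with $\int h=o(1)$, starting where $\rho\geq\frac32\rho_0$, the normal varies by $o(1)$, and the curve does not reach the boundary of $\Sigma_0$.

Cover the sphere by finitely many double caps $\{|\nu\pm e|<\epsilon\}$. Applying Lemma \ref{tilt} twice, we find two of them, with centres $e_1,e_2$ such that $|e_1\wedge e_2|\geq k_0/2$, each containing the normal on a subset of $B_1\cap\{\rho\geq2\rho_0\}$ of area at least $c$.

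Where $|\nu\pm e_i|<2\epsilon$, the straight lines of $e_i^\perp$ lift to $\Sigma_0$, and the lifted flows preserve $|\nu\cdot e_i|\mathcal H^m$. Average over the starting point and the direction. We find a point in $B_1$ from which all rays, except a fraction $o(1)$, lift up to length $3$ with $\int h=o(1)$. The union $S_i\subset B_5$ of these lifts projects onto all but $o(1)$ of the unit ball of $e_i^\perp$. Hence it also projects onto all but $o(1)$ of the unit ball of $e_1^\perp\cap e_2^\perp$.

By the coarea formula, there is a $2$-plane parallel to $e_1$ and $e_2$ which meets $S_1$ and $S_2$, and such that $\int h^2=o(1)$ along its intersection with $\Sigma_0\cap B_\Lambda$. In this plane, the curve of $\Sigma_0$ through a point of $S_i$ continues for a length $\Lambda/2$ in both directions, with $|\nu\pm e_i|<2\epsilon$. The two curves must cross. At the crossing, $\nu$ is close to both $\pm e_1$ and $\pm e_2$, which is absurd.
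\end{proof}

For $p\in\Sigma_0$, let $\kappa_\pm(p)$ be the inverse radius of the largest open ball which is tangent to $\Sigma$ at $p$ on the side $\pm\nu$ and does not meet $\Sigma$:
\begin{equation}\label{kappa}
\kappa_\pm(p):=\max\Big(0,\ \sup_{y\in\Sigma\setminus\{p\}}\frac{\pm2\nu(p)\cdot(y-p)}{|y-p|^2}\Big).
\end{equation}

\begin{lemma}\label{barrier}
\begin{itemize}
\item[(i)] Let $p_j\in\Sigma$, $R_j=\rho(p_j)\to\infty$, and let $S$ be a local Hausdorff limit of $(\Sigma-p_j)/R_j$. If $\Psi$ is smooth and $\Psi|_S$ has a local minimum at a point $y$ where $\nabla\Psi\neq0$, then the trace of $\nabla^2\Psi(y)$ on $\nabla\Psi(y)^\perp$ is nonnegative.
\item[(ii)] Where $\rho$ is large, $c/r\leq\kappa_++\kappa_-\leq C/r$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\psi$ be smooth, with $\psi_+$ compactly supported. Set $R=R_j$, $f=\psi_+((x-p_j)/R)$ and $\zeta=f^M$, which is a cutoff of scale $R$ by \eqref{dist}. We apply the divergence theorem on $\Sigma_0$ to $\chi^2\nabla_{\R^n}f^{2M+1}$. Using $|H|\leq C\bar\tau+\cR$, \eqref{L2} and $\zeta_1\leq R^{-0.98}\zeta+CR^{-10}$, we get
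\begin{equation}\label{var}
\cZ+\int_{\Sigma_0}\zeta^2\tr_{T\Sigma}\nabla^2\psi\leq CR\int\zeta^2\dd q+o(1)\leq o(1)\int\zeta^2\dd\mu+o(1).
\end{equation}
We may modify $\psi$ away from $S$, so it is enough that $\psi_+|_S$ has compact support in the region considered.

(i) Assume that $\Psi(y)=0$ and that the trace is negative. Let $\psi=\epsilon'-\Psi+\Lambda\Psi^2-\epsilon|\cdot-y|^2$. For $\Lambda$ large and $\epsilon$ small, the trace of $\nabla^2\psi$ on every hyperplane is at least $c>0$ in a small ball centred at $y$. For $\epsilon'>0$ small, $\psi_+|_S$ has compact support in this ball. Then \eqref{var} gives $\int\zeta^2\dd\mu=o(1)$. But $\psi(y)>0$, and every ball of radius $2$ centred on $\Sigma$ has $\mu$-measure at least $c$.

(ii) The description of the sheets gives $\kappa_\pm\leq C/r$, and $\kappa_++\kappa_-\geq c/d$ when $d\leq\bar\rho$. It remains to exclude that $R_j(\kappa_++\kappa_-)(p_j)\to0$. In that case, after a rotation, $S\subset\{x_n=0\}$. Moreover $B_{cR_j}(p_j)$ meets only one sheet, since any other would enter a tangent ball.

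We now spread this area bound, in the spirit of \cite{cm}. Take $\psi=h(|x'|)+\Lambda x_n^2$, where $h(t)=t^{-m}-t_0^{-m}$ for $t\geq c/2$, $h>0$ on $[0,t_0)$, and $t_0$ is a large constant. For large $\Lambda$ and $e=e_n$,
\[
\tr_{T\Sigma}\nabla^2\psi\geq\Delta h+\Lambda\omega^2,\qquad\text{and }\Delta h>0\text{ for }|x'|\geq c/2.
\]
So \eqref{var} gives $\int\zeta^2\dd\mu+\Lambda\int_{\Sigma_0}\zeta^2\omega^2\leq CR_j^m$ for large $j$, with $C$ independent of $\Lambda$. Also $\cZ=o(R_j^m)$ by \eqref{L2}. Since $\Lambda$ is arbitrary, this contradicts Lemma \ref{tilt} at the point of $Z$ given by \eqref{dist}.
\end{proof}

\section{Proof of Theorem \ref{th1}}\label{sec4}

Let $n\leq7$, and assume by contradiction that $u$ is stable, not constant and not planar. By Lemma \ref{curv}, the results of section \ref{sec3} apply.

\begin{proof}[The inequality for the tangent balls]
We begin with the two-point computation of \cite{br1,br2,al}, in a form that allows a nonsmooth obstacle.

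\begin{lemma}\label{two}
Let $\Gamma$ be a smooth oriented hypersurface which is relatively open in a closed set $S$. Define $\kappa_+$ on $\Gamma$ by \eqref{kappa}, with $S$ instead of $\Sigma$. Let $\theta\geq\kappa_+$ be smooth, with equality at $x$. In a principal frame at $x$, with curvatures $\lambda_i$ and the convention $0/0=0$, set
\[
\mathcal B:=\Delta\theta+|A|^2\theta-\sum_i\frac{2\theta_i^2}{\theta-\lambda_i}.
\]
\begin{itemize}
\item[(i)] If $\theta(x)>0$ and the supremum is attained at a point $y$ near which $S$ is a smooth hypersurface, then
\[
\mathcal B\geq-C\,\frac{|H(x)|+|H(y)|}{|x-y|^2}-\frac{2|\nabla H(x)|}{|x-y|}.
\]
\item[(ii)] If $\Gamma$ is minimal and $S$ has the property in Lemma \ref{barrier} (i), then $\mathcal B\geq0$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\ell=y-x$. The function $Y(x,y)=\frac12\theta(x)|\ell|^2-\nu(x)\cdot\ell$ is nonnegative on $\Gamma\times S$. Suppose that it vanishes at $(x,y)$, with $y\neq x$. Let $Q$ be the reflection in $\ell^\perp$, and $N:=\nu-\theta\ell=Q\nu$. The condition $\partial_{x_i}Y=0$ reads $\theta_i|\ell|^2=2(\theta-\lambda_i)\ell_i$. Using it, we find that
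\begin{gather*}
\nabla_yY=-N,\qquad\nabla_y^2Y=\theta\,\mathrm{Id},\qquad\nabla_y\partial_{x_i}Y=-(\theta-\lambda_i)Qe_i,\\
\Delta_xY=\tfrac12|\ell|^2(\mathcal B-H\theta^2)+m\theta-H+\nabla H\cdot\ell.
\end{gather*}
Set $\Psi(y'):=Y\big(\exp_x([Q(y'-y)]^\top),y'\big)$, where $\top$ is the projection onto $T_x\Gamma$. Then $\Psi|_S$ has a minimum at $y$, $\nabla\Psi(y)=-N$, and
\[
\tr_{N^\perp}\nabla^2\Psi(y)=\Delta_xY-2(m\theta-H)+m\theta=\tfrac12|\ell|^2(\mathcal B-H\theta^2)+H+\nabla H\cdot\ell.
\]
This trace is at least $-|H(y)|$ in case (i), and nonnegative in case (ii). Since $\theta|\ell|\leq2$, we are done when the supremum is attained.

It remains to complete (ii). If $\theta(x)=0$, then $x$ is a minimum point of $\theta$, and $\mathcal B\geq0$. Otherwise, if the supremum is not attained, $\theta(x)$ is the largest curvature $\lambda_1$. As $\Gamma$ stays outside the tangent ball, the cubic form $\nabla A$ vanishes on the eigenspace of $\lambda_1$. In normal coordinates and a radially parallel frame, let
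\[
X=e_1+x_1\sum_{\lambda_j<\lambda_1}\frac{\theta_j}{\lambda_1-\lambda_j}e_j,
\]
with coefficients frozen at $x$. The function $\theta|X|^2-A(X,X)\geq0$ vanishes at $x$. Its gradient gives $\theta_i=\nabla_iA_{11}$, which is zero when $\lambda_i=\lambda_1$. By the Codazzi equation and $\Delta A=-|A|^2A$, its Laplacian at $x$ equals $\mathcal B$.
\end{proof}

The same holds for $\kappa_-$, with $-\lambda_i$ instead of $\lambda_i$. We combine the two sides by setting
\[
\kappa:=\max\big(\kappa_++\kappa_-,\ \tfrac{101}{100}\kappa_+,\ \tfrac{101}{100}\kappa_-\big),\qquad h:=\log\kappa.
\]
The sum improves the gradient term, since by Cauchy-Schwarz
\[
\frac{(\partial_i\kappa_+)^2}{\kappa_+-\lambda_i}+\frac{(\partial_i\kappa_-)^2}{\kappa_-+\lambda_i}\geq\frac{(\partial_i\kappa_++\partial_i\kappa_-)^2}{\kappa_++\kappa_-}.
\]
The other two entries discard a side whose ball is much larger than the other one. Where $\kappa=\frac{101}{100}\kappa_\pm$, we have $\kappa_\pm\mp\lambda_i\leq\kappa_++\kappa_-\leq\frac{101}{100}\kappa_\pm$. Hence, when the sides entering $\kappa$ are semiconvex and satisfy $\mathcal B\geq0$, we obtain a.e., and therefore in the sense of distributions,
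\begin{equation}\label{logk}
\Delta h\geq-|A|^2+\tfrac9{10}|\nabla h|^2.
\end{equation}

On $\Sigma$ this holds up to errors, which we estimate in two regions. For Lipschitz $\varphi\geq0$ with compact support where $\rho$ is large, let
\[
\mathcal E(\varphi):=\int\big(\nabla\varphi\cdot\nabla h+\tfrac9{10}\varphi|\nabla h|^2-\varphi|A|^2\big).
\]
Fix a large constant $\Lambda$, and consider first the region $\{\kappa\geq\Lambda/\rho\}$. Each side entering $\kappa$ satisfies $\kappa_\pm\geq\kappa/101\gg1/\rho$. Its ball touches the next sheet at a single nondegenerate point $y_\pm$, with $|y_\pm-p|$ comparable to $1/\kappa$. Thus $\kappa_\pm$ is smooth, and $p\mapsto y_\pm$ is an involution with bounded Jacobian which preserves $\kappa_\pm$. The first order condition and the bound on the angle between sheets give $|\nabla h|\leq C\sqrt{\kappa/\rho}$. Since $\kappa\leq C/\log\rho$, Lemma \ref{two} (i) and \eqref{toda} show that, for $\varphi$ supported in this region,
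\begin{equation}\label{regI}
\mathcal E(\varphi)\leq\int\varphi\Big(\cR(p)+\sum\cR(y_\pm)\Big),
\end{equation}
where the sum runs over the sides entering $\kappa$.

We cover the region $\{\kappa\leq\Lambda/\rho\}$ by \emph{pieces}, that is, geodesic balls of radius $c(\Lambda)\rho$, with bounded overlap. By Lemma \ref{barrier} (ii), $r$ and $1/\kappa$ are comparable to $\rho$ on each piece. We claim that $|\nabla h|\leq C/\rho$ on a piece, and that for $\varphi$ supported in it
\begin{equation}\label{regII}
\mathcal E(\varphi)\leq\epsilon(\rho)\rho^{m-2}\sup\big(\varphi+\rho|\nabla\varphi|\big),\qquad\text{with }\lim_{\rho\to\infty}\epsilon(\rho)=0.
\end{equation}
Indeed, take pieces with $\rho\to\infty$, and rescale them by $\rho$. By \eqref{toda}, the rescaled mean curvature tends to $0$ in $C^{1,1/10}$. So the pieces are bounded in $C^{3,1/10}$, and a subsequence converges to a minimal hypersurface $\Gamma$. It is relatively open in a set $S$ as in Lemma \ref{barrier} (i).

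In graph coordinates, parametrize the points $y$ of \eqref{kappa} near $p$ by their displacement from $p$, and keep the other points fixed. Then $\kappa_\pm$ and $\kappa$ are suprema of functions bounded in $C^{1,1/10}$. They converge uniformly to the corresponding functions for $(\Gamma,S)$. For such suprema, uniform convergence implies bounded a.e. convergence of the gradients. Since $\Gamma$ is smooth, the limits are semiconvex, and they satisfy \eqref{logk} by Lemma \ref{two} (ii). This proves the claim.
\end{proof}

\begin{proof}[The destabilizing test function]
We choose in turn $\epsilon$ small, and $\rho_1\ll D_1\ll D\ll R$. Let $\zeta$ be a cutoff of scale $R$ with $\cZ\geq1$. Set
\[
F_0:=\min\big(1,(D_1\kappa)^{11/5}\big),\qquad\vartheta:=\min\big(1,(2-r/D)_+\big)^M,\qquad F:=F_0\vartheta,
\]
with $F_0:=1$ on $\{\rho\leq\rho_1\}$. By Lemma \ref{barrier} (ii), $F=1$ on $\{\rho\leq4\rho_1\}$. The function $F$ is slow, uniformly in $D_1$ and $D$, and it is supported in $\{\rho\leq C_D\}$. Hence all the terms containing $\zeta_1$ or $\nabla\zeta$ are $o(\cZ)$ as $R\to\infty$. Let
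\[
\mathcal Q:=\int\chi^2F^2\zeta^2\dd q.
\]
By Lemmas \ref{upper} and \ref{barrier} (ii), for every fixed $C'$,
\begin{equation}\label{far}
\int F_0^2\zeta^2|\nabla\vartheta|^2+\int_{\{D\leq r\leq C'D\}}F_0^2\zeta^2\dd q\leq C(D_1/D)^{22/5}D^{m-2}\cZ.
\end{equation}
Since $m-2\leq4$, this is $o(\cZ)$ as $D\to\infty$. Now let
\[
\Phi:=\frac{242}{265}\min\big((D_1\kappa)^{22/5},(D_1\kappa)^{-9/10}\big),\qquad\varphi:=\Phi\chi^2\vartheta^2\zeta^2.
\]
As functions of $h$, we have $\Phi'+\frac9{10}\Phi=F_0'^2$ and $\Phi\leq0.92F_0^2$. In $\mathcal E(\varphi)$, the term containing $\nabla\chi$ is at most $C(\rho_1)D_1^{-9/10}\cZ$. The term containing $\nabla\vartheta$ is handled by Cauchy-Schwarz and \eqref{far}. Therefore
\begin{equation}\label{cost}
(1-\epsilon)\int\zeta^2|\nabla F|^2\leq0.92\int\chi^2\zeta^2|A|^2F^2+\mathcal E(\varphi)+\epsilon\cZ.
\end{equation}

To estimate $\mathcal E(\varphi)$, we split $\varphi$ by a partition of unity into a part supported in $\{\kappa\geq\Lambda/\rho\}$ and parts supported in the pieces.

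For the first part we use \eqref{regI} and change variables to $y=y_\pm$. We have $\Phi(p)\leq CF_0(y)^2$ and $r(y)\leq CD$. The points with $\rho(y)\leq2\rho_1$ contribute at most $C(\rho_1)D_1^{-9/10}\cZ$. By Lemma \ref{weighted} (i) and \eqref{far}, the total is at most $\epsilon(\mathcal Q+\cZ)$.

Next, let $\Phi_*(t):=\min((D_1/t)^{22/5},(t/D_1)^{9/10})$. By \eqref{regII}, a piece with $t\leq\rho\leq2t$ contributes at most $C\epsilon(t)\Phi_*(t)t^{m-2}\zeta^2$, and only the scales $t\leq CD$ occur. By \eqref{dist} and Lemma \ref{lower}, there is $z\in Z$ within distance $Ct$ of the piece, and $t^{m-2}\leq Cq(B_t(z))$. For fixed $t$, the balls $B_t(z)$ attached to the pieces have bounded overlap, because $d\geq ct$ on each piece. So the pieces contribute at most
\[
C\sum_{t\leq CD,\ t\text{ dyadic}}\epsilon(t)\Phi_*(t)\int_{\{\rho\leq2t\}}\zeta^2\dd q+o(1).
\]
Exchange the sum and the integral. As $D_1\to\infty$ we have, uniformly in $\rho$,
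\[
\sum_{t\geq\rho/2}\epsilon(t)\Phi_*(t)\leq o(1)\min\big(1,(D_1/\rho)^{22/5}\big)\leq o(1)F_0^2.
\]
By \eqref{count} and \eqref{far}, this contribution is again at most $\epsilon(\mathcal Q+\cZ)$.

Finally, $\mathcal G(F)\geq(|A|^2+\frac12\bar\tau)F^2$. Inserting \eqref{cost} into Lemma \ref{weighted} (ii), we obtain
\[
c\cZ+\tfrac1{20}\mathcal Q\leq C\epsilon(\mathcal Q+\cZ),
\]
with $c$ and $C$ independent of $\epsilon$. Since $\cZ\geq1$, this is impossible for small $\epsilon$. Theorem \ref{th1} is proved.
\end{proof}

\section{Proof of Theorem \ref{th2}}

By Lemmas \ref{bound} and \ref{basic}, a bounded solution with $\partial_nu>0$ is stable. In view of Theorem \ref{th1}, only $n=8$ remains. Assume by contradiction that $u$ is not planar.

\begin{proof}[The energy bound]
We follow \cite{ac}. As $t\to\infty$, the translates $u^t:=u(\cdot+te_8)$ converge to a stable solution of seven variables, which is planar or equal to $1$ by Theorem \ref{th1}. Let $\mathsf E(u):=\frac12(\Delta u)^2+\frac\beta2|\nabla u|^2+W(u)$, and let $\eta$ be a standard cutoff between $B_R(x_0)$ and $B_{R+1}(x_0)$. By \eqref{efk},
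\[
\frac{\dd}{\dd t}\int\eta\,\mathsf E(u^t)=\int\partial_8u^t\big(\Delta\eta\,\Delta u^t+2\nabla\eta\cdot\nabla\Delta u^t-\beta\nabla\eta\cdot\nabla u^t\big).
\]
Since $\partial_8u^t>0$ and $\int_0^\infty\partial_8u^t\,\dd t\leq2$, we get $\int_{B_R(x_0)}\mathsf E(u)\leq CR^7$ for all $x_0$ and $R\geq1$. Each unit ball centred on $\Sigma$ carries an energy at least $c$. Therefore
\begin{equation}\label{area}
\Sigma\cap B_R(x_0)\text{ is covered by }CR^7\text{ unit balls.}\qedhere
\end{equation}
\end{proof}

\begin{proof}[Flatness of the limits]
We use Wickramasekera's regularity and compactness theorem \cite{wic}, in the following form. Consider the stationary integral $7$-varifolds in $\R^8$ whose singular set is $\mathcal H^6$-null, and whose regular part satisfies $\int|A|^2\eta^2\leq\int|\nabla\eta|^2$ for all $\eta\in C^1_0$. Their singular set is discrete. A sequence of such varifolds with locally bounded masses has a subsequence converging to another one, smoothly away from the singular set of the limit.

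Let $\mathbf V\neq0$ be such a varifold, with mass at most $CR^7$ in $B_R$, and suppose that locally on its regular part $\nu_8$ does not change sign. We claim that $\mathbf V$ is a union of parallel hyperplanes. Indeed, a tangent cone at infinity has the same properties, so its link is smooth and compact. On the link, $\Delta|\nu_8|=-|A|^2|\nu_8|$. Hence on each component either $A=0$ or $\nu_8=0$. In the second case the cone over the component is invariant in the direction $e_8$, so it is smooth at its vertex, and again flat. Two equators intersect, so the cone is a single hyperplane. The convergence to it is then smooth, which forces the tangent plane of $\mathbf V$ to be constant.

We apply the claim twice. First, along a critical sequence, the hypersurfaces $(\Sigma-y_j)/b_j$ have bounded curvature, and bounded area by \eqref{area}. By \eqref{toda}, a subsequence converges in $C^2$, with finite multiplicity, to a minimal hypersurface. The limit is embedded by the maximum principle, stable by Lemma \ref{reduced}, and inherits the sign condition from $\partial_8u>0$. So it is flat. This proves (F), and the results of section \ref{sec3} apply.

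Second, fix $z_0\in Z$. By \eqref{area} and \eqref{L2}, $\mu(B_R(x_0))\leq CR^7$ and $q(B_R(z_0))\leq CR^5$ for $R\geq1$. Along a sequence $R\to\infty$, the sets $(Z-z_0)/R$ converge to a closed set $Z_\infty$, and $(\Sigma_0-z_0)/R$ converges to a varifold $\mathbf V$. By Lemma \ref{lower} and a covering argument, $Z_\infty$ has locally finite $\mathcal H^5$ measure.

Away from $Z_\infty$, \eqref{dist} bounds the curvature. As above, $\mathbf V$ is there a smooth stable minimal hypersurface with integer multiplicity, which satisfies the sign condition. By the mass bound and the size of $Z_\infty$, this set carries no mass and no first variation. It has zero capacity in the regular part of $\mathbf V$, and does not disconnect it locally. Hence stability holds on the whole regular part, and so does the sign condition, by the strong maximum principle for $\nu_8$.

By the claim, $\mathbf V$ is carried by hyperplanes with a common normal $e$. For this $e$, the convergence of the varifolds and the bound on $q$ give
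\[
\mu\big(B_R(z_0)\cap(Z\cup\{\omega>k_0\})\big)=o(R^7).
\]
This contradicts Lemma \ref{tilt}, and completes the proof of Theorem \ref{th2}.
\end{proof}

\end{document}
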